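\documentclass[11pt]{article}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Chi}{\mathcal{X}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Isolated singularities in a bulk-surface free boundary problem for cell polarization}
\author{Claude}
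\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study a bulk-surface reaction-diffusion model for cell polarization in the limit of saturated deactivation. In this limit the active protein solves a parabolic obstacle problem that is coupled to the other species. We prove that for almost every smooth time-dependent signal the singular points of the free boundary are isolated in space-time. This holds for all rate constants, all initial data and in every dimension. As a consequence the polarized region moves continuously in measure and has a $C^1$ boundary outside a closed countable set of times. No monotonicity in time is assumed. The same proof shows that the singular set of the classical parabolic obstacle problem is locally finite for almost every positive forcing term.
\end{abstract}

\tableofcontents

\section{Introduction}

A cell that is exposed to a chemical gradient marks its front by activating certain proteins on one part of its membrane. When the stimulus changes, the marked region has to follow. It moves, splits, merges with other regions, or disappears and forms again elsewhere. This paper is about the geometry of these events in a model in which the region has a sharp boundary.

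\medskip
We use the model of Niethammer, R\"oger and Vel\'azquez \cite{NRV20}, which goes back to \cite{RR14}. The cell is a domain $\Omega$ with membrane $\Gamma=\partial\Omega$. The unknowns are the concentrations $u$ and $v$ of the active and the inactive protein on $\Gamma$, and the concentration $w$ of the inactive protein in $\Omega$. Given a signal $c=c(x,t)>0$ they solve
\begin{align}
\partial_t u&=\Delta_\Gamma u+\Big(a_1+\frac{a_2u}{a_3+u}+c\Big)v-a_4\xi &&\text{on }\Gamma\times(0,T),\label{eq1}\\
\partial_t v&=\Delta_\Gamma v-\Big(a_1+\frac{a_2u}{a_3+u}+c\Big)v+a_4\xi-a_5v+a_6w &&\text{on }\Gamma\times(0,T),\label{eq2}\\
\partial_t w&=D\Delta w &&\text{in }\Omega\times(0,T),\label{eq3}\\
-D\frac{\partial w}{\partial\nu}&=-a_5v+a_6w &&\text{on }\Gamma\times(0,T),\label{eq4}
\end{align}
with the Michaelis-Menten law $\xi=u/(\eps+u)$. The constant $\eps$ is small if the deactivating enzyme is saturated, which is a classical mechanism of signal amplification \cite{GK81}. In the limit $\eps\to0$ the rate law becomes
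\begin{equation}\label{eq5}
u\ge0,\qquad 0\le\xi\le1,\qquad u\xi=u .
\end{equation}
Then $u$ can vanish on open sets, and $\{u(\cdot,t)>0\}$ is the polarized region.

Logioti, Niethammer, R\"oger and Vel\'azquez \cite{LNRV21} combine the limit $\eps\to0$ with a fast reaction limit in which $c,a_5,a_6$ and $D$ become large and the feedback term $a_2u/(a_3+u)$ drops out. They obtain nonlocal obstacle problems, prove an $L^1$-contraction property, and raise the question whether the polarized region changes continuously in time. Later work shows that it can jump or oscillate at the initial time, and gives conditions for continuity at that time and for axisymmetric monotone data \cite{LNRV23,LNRV24}. Solutions with small mass are described in \cite{FNV26,NRV26}.

Here we let only $\eps$ tend to zero and study \eqref{eq1}-\eqref{eq5}. This system retains the feedback and the time-dependent diffusion in the cytosol. Our aim is to describe its free boundary $\partial\{u>0\}$ at all positive times, for arbitrary data.

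\bigskip
The function $u$ solves a parabolic obstacle problem
\begin{equation}\label{eq:obs}
\partial_tu-\Delta u=-f\Chi_{\{u>0\}}+bu,\qquad u\ge0,\qquad f\ge0\ \text{ on }\{u=0\},
\end{equation}
where $f=a_4-(a_1+c)(u+v)$ may change sign and $b$ is bounded. Free boundary points with $f>0$ are \emph{regular} or \emph{singular}, according to whether the blow-up is a half-space solution or a polynomial. The remaining ones are \emph{degenerate}, that is, $f$ and $\nabla f$ vanish there. New polarized patches are born at degenerate points.

Our main result (cf.~Theorem \ref{T.main}) states that \emph{for almost every signal the degenerate points are locally finite in space-time, and the singular points are isolated and can accumulate only at degenerate points}. Hence the polarized region moves continuously in measure, and its boundary is of class $C^1$ except at a closed countable set of times (Corollary \ref{C.main}). The proof also applies to the classical problem, in which $f$ is given and $b=0$. For almost every smooth $f>0$ we obtain finitely many singular points on compact subsets of space-time, in every dimension (Theorem \ref{T.classical}). Singular points cannot be avoided altogether, see Remark \ref{R.sharp}.

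\medskip
The regularity theory for obstacle problems begins with Caffarelli \cite{Caf77}. For parabolic problems without monotonicity in time, the blow-ups are classified in \cite{CPS04}, and the singular set is covered by manifolds in \cite{Bla06,LM15}. For special data this set is a whole hypersurface in space-time, as $u=\frac12x_n^2$ shows. Schaeffer \cite{Sch74} conjectured that generic solutions of the stationary problem have no singular points. This was proved by Monneau \cite{Mon03} for $n=2$, by Figalli, Ros-Oton and Serra \cite{FRS20} for $n\le4$ and by Kim \cite{Kim26} for $n=5$. For the Stefan problem the singular set has parabolic dimension at most $n-1$, and for $n=3$ the singular times have dimension at most $\frac12$ \cite{FRS24}. The first bound is extended to variable $f$ in \cite{MR26}. These parabolic results assume that $u$ increases in time, which fails for a polarized region that follows a moving signal. We have not found in the literature a generic bound on the singular set without such an assumption.

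\medskip
The approach of \cite{FRS20,FRS24} rests on high order expansions along a monotone one-parameter family of solutions. We use $n+1$ parameters instead, $n=\dim\Gamma$, and only the first blow-up. We perturb the signal by $n+1$ short pulses with amplitudes $\beta\in\R^{n+1}$, and prove that $\beta$ is a Lipschitz function of the position $(x,t)$ of a singular point. The area formula then shows that almost every $\beta$ has finitely many singular points.

The main difficulty arises if the blow-up is $\frac12x_n^2$. The difference of two solutions then solves a heat equation with absorption on an unknown set near $\{x_n=0\}$. Depending on this set it may obey a Dirichlet condition, a Neumann condition, or anything in between. The main new tool is an explicit indefinite quadratic form that decreases in all of these cases (Lemma \ref{L.form}).

Several ingredients are borrowed. We use the monotonicity formulas of Weiss \cite{Wei99} and Monneau \cite{Mon03} in the form of \cite{Bla06,LM15}. Lemma \ref{L.flat} is a variant of the second blow-up argument in \cite{FS19,FRS24}. Invariant cones defined by quadratic forms are familiar from inertial manifolds \cite{MS88} and from the Kalman-Yakubovich lemma in control theory, and the first step of Proposition \ref{P.cone} is close to an ODE lemma of Merle and Zaag \cite{MZ98}. Our notion of genericity is a form of prevalence \cite{HSY92}.

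Two questions remain open. We do not exclude that singular points accumulate at a degenerate point. Moreover, the result does not cover the fast reaction limits of \cite{LNRV21}. There $f$ responds instantaneously to the positivity set, and we have no substitute for the estimates \eqref{eq:reg} and \eqref{eq:stab} below.

\bigskip
The paper is organized as follows. In Section \ref{S2} we pass to the limit $\eps\to0$ and collect estimates for \eqref{eq1}-\eqref{eq5}. Section \ref{S3} deals with the blow-up of one solution and locates its zero set near a singular point. In Section \ref{S4} we construct the quadratic form and apply it to the difference of two singular solutions. Section \ref{S5} contains the Lipschitz estimate and the main theorems.

\subsection{Notation and Assumptions}

\textbf{Notations:} We write $\Gamma_T=\Gamma\times(0,T)$, $z=(x,t)$ and $\Delta=\Delta_\Gamma$ for functions on $\Gamma$. The symbol $\nabla$ denotes the spatial gradient, and $\dist(z_1,z_2)=\dist(x_1,x_2)+|t_1-t_2|$. Parabolic cylinders are $Q_r(z)=B_r(x)\times(t-r^2,t+r^2)$ and $Q_r^-(z)=B_r(x)\times(t-r^2,t]$. We use standard linear parabolic theory \cite{Lie96} without further reference.

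Let $d\gamma=(4\pi)^{-n/2}e^{-|y|^2/4}dy$. We denote the scalar product and the norm of $L^2(\gamma)$ by $\la\cdot,\cdot\ra$ and $\|\cdot\|$, and the norms of $H^1(\gamma)$ and its dual by $\|\cdot\|_1$ and $\|\cdot\|_{-1}$. The embedding $H^1(\gamma)\subset L^2(\gamma)$ is compact, and $\||y|\varphi\|\le C\|\varphi\|_1$. We set
\[
\cL=-\Delta+\tfrac12y\cdot\nabla-1,\qquad \cB(\varphi,\psi)=\la\nabla\varphi,\nabla\psi\ra-\la\varphi,\psi\ra .
\]
The Hermite polynomials of degree $k$ are eigenfunctions of $\cL$ with eigenvalue $\frac k2-1$. The orthogonal projection onto the affine functions is $P$. Finally, $\zeta$ is a smooth radial cut-off function that equals $1$ on $B_1$ and is positive exactly on $B_2$.

\medskip
\textbf{Assumptions:} The set $\Omega\subset\R^{n+1}$, $n\ge1$, is a bounded domain with smooth connected boundary. We fix $a_1,a_2\ge0$ and $a_3,\dots,a_6,D,T>0$, as well as continuous nonnegative initial data $(u_0,v_0,w_0)\not\equiv0$. A \emph{signal} is a positive function $c\in C^\infty(\Gamma\times[0,T])$.

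A property holds for \emph{almost every} signal if the following is true. Let $\bar c$ be smooth and let $(\varphi_k)_k$ have dense span in $C^\infty(\Gamma\times[0,T])$. Let $\omega_k$ be independent real random variables with densities such that
\begin{equation}\label{eq:random}
c=\bar c+\sum_k\omega_k\varphi_k
\end{equation}
converges almost surely in $C^\infty$. Then, almost surely on the event $\{c>0\}$, the function $c$ has the property. In particular such a property holds for a dense set of signals.

\section{The limit of saturated deactivation}\label{S2}

The sum $\sigma=u+v$ does not see $\xi$, since
\begin{equation}\label{eq:sigma}
\partial_t\sigma-\Delta\sigma=a_6w-a_5v .
\end{equation}
It is therefore smoother than $u$ and $v$. We put
\begin{equation}\label{eq:fb}
f=a_4-(a_1+c)\sigma,\qquad b=\frac{a_2v}{a_3+u}-a_1-c,\qquad \Phi=f-bu .
\end{equation}
By a solution we mean continuous nonnegative functions $u,v,w$ that attain the initial data, with $u,v\in W^{2,1}_p$ for positive times and all $p<\infty$, and with $w$ a weak solution of \eqref{eq3}, \eqref{eq4}.

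\begin{theorem}\label{T.limit}
For every signal the solutions of \eqref{eq1}-\eqref{eq4} with $\xi=u/(\eps+u)$ converge uniformly as $\eps\to0$ to the unique solution of \eqref{eq1}-\eqref{eq5}. It satisfies \eqref{eq:obs}, and $v>0$ on $\Gamma_T$. Let $I\subset(0,T)$ be compact. For $c,c_1,c_2$ in a neighborhood of a given signal and all $t\le T$ we have
\begin{gather}
\|u\|_{W^{2,1}_\infty(\Gamma\times I)}+\|\sigma\|_{C^{7/2,7/4}(\Gamma\times I)}\le C,\label{eq:reg}\\
\|u_1-u_2\|_{L^\infty(\Gamma\times(0,t))}+\|\sigma_1-\sigma_2\|_{C^{3/2,3/4}(\Gamma\times[0,t])}\le C\int_0^t\|c_1-c_2\|_{L^\infty(\Gamma)}\,dt' .\label{eq:stab}
\end{gather}
\end{theorem}

\begin{proof}
For $\eps>0$ a contraction argument in $C^0$ gives a local solution. It is nonnegative because the reaction terms are quasi-positive. The maximum principle bounds $w$ up to time $t$ by the larger of $\sup w_0$ and $\frac{a_5}{a_6}\sup_{\Gamma\times[0,t]}\sigma$. With \eqref{eq:sigma} and Gronwall's lemma we obtain a bound for $u,v,w$ that is independent of $\eps$. Hence the solution is global and all reaction terms are bounded. A subsequence converges uniformly, and weakly in $W^{2,1}_p$ for positive times. Since $0\le u(1-\xi)\le\eps$, the limit solves \eqref{eq1}-\eqref{eq5}.

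Almost everywhere in $\{u=0\}$ we have $\partial_tu=\Delta u=0$. Thus every solution satisfies $\min\{u,\partial_tu-\Delta u+\Phi\}=0$, which gives \eqref{eq:obs}. For two solutions of this equation with forcing terms $\Phi_1,\Phi_2$, the maximum principle in $\{u_1>u_2\}$ and in $\{u_2>u_1\}$ yields
\begin{equation}\label{eq:comp}
\|(u_1-u_2)(t)\|_{L^\infty}\le\|(u_1-u_2)(t_0)\|_{L^\infty}+\int_{t_0}^t\|\Phi_1-\Phi_2\|_{L^\infty}\,dt' .
\end{equation}
Let $M(t)$ be the supremum of $|u_1-u_2|+|v_1-v_2|$ up to time $t$. Then $|w_1-w_2|\le\frac{a_5}{a_6}M$, and \eqref{eq:sigma} and \eqref{eq:comp} give $M(t)\le C\int_0^t(M+\|c_1-c_2\|_{L^\infty})$. Gronwall's lemma and $L^p$ estimates for \eqref{eq:sigma} prove \eqref{eq:stab}. In particular the solution is unique.

If $v$ vanishes at a point of $\Gamma_T$, then it vanishes at all earlier times by the strong maximum principle. By \eqref{eq2} so do $\xi$, $u$ and $w|_\Gamma$, and by \eqref{eq4} and Hopf's lemma so does $w$. This contradicts the assumption on the data.

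For positive times $u,v\in C^{3/2,3/4}$. Schauder theory gives first $w\in C^{5/2,5/4}$ and then the bound for $\sigma$ in \eqref{eq:reg}. We recall the standard argument for $u$. Let $u(z_0)=0$ and $S(r)=\sup_{Q_r(z_0)}u$. The caloric function in $Q_r(z_0)$ with the boundary values of $u$ is nonnegative and differs from $u$ by at most $Cr^2$. By Harnack's inequality it is at most $C_\theta r^2$ on $B_{r/2}(x_0)\times\{t_0-\theta^2r^2\}$. Hence it is at most $C_\theta r^2+Ce^{-1/(C\theta^2)}S(r)$ in $Q_{\theta r}(z_0)$. For a small fixed $\theta$ we find $S(\theta r)\le\theta^3S(r)+Cr^2$, so that $S(r)\le Cr^2$. Schauder estimates in maximal cylinders contained in $\{u>0\}$ now bound $D^2u$ and $\partial_tu$.
\end{proof}

We call $z\in\Gamma_T$ \emph{degenerate} if $f(z)=0$ and $\nabla f(z)=0$.

\begin{lemma}\label{L.deg}
If $z\in\Gamma_T$ and $u(z)=0$, then $f(z)>0$ or $z$ is degenerate.
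\end{lemma}

\begin{proof}
We have $\partial_tu-\Delta u-bu\ge-f$, hence $u>0$ in $\{f<0\}$. Suppose that $f(z)=0$ and $\nabla f(z)\neq0$. By \eqref{eq:reg}, in suitable coordinates centered at $z$ the set $\{f<0\}$ contains $\{x_1>C(|x|^2-t),\ t\le0\}$. Hopf's lemma gives $\nabla u(z)\ne0$, which is impossible at a minimum of $u$.
\end{proof}

\section{Blow-up at free boundary points}\label{S3}

We fix a signal $c_*$ and a point $z_*=(x_*,t_*)\in\Gamma_T$ with $u_*(z_*)=0<f_*(z_*)$. In Sections \ref{S3} and \ref{S4} we consider pairs $(z,c)$ near $(z_*,c_*)$ with $u(z)=0$. All constants are uniform in such pairs.

\subsection{Monotonicity formulas}

A smooth orthonormal frame near $x_*$ identifies the tangent spaces with $\R^n$. For $z=(x_0,t_0)$ the function $\tilde u(x,t)=u(\exp_{x_0}x,t_0+t)/f(z)$ solves
\begin{equation}\label{eq:chart}
\partial_t\tilde u-\dv(A\nabla\tilde u)-\mathbf g\cdot\nabla\tilde u-\tilde b\tilde u=-\tilde f\Chi_{\{\tilde u>0\}} .
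\end{equation}
Here $A$ and $\mathbf g$ are smooth in $(x,x_0)$, $A(0)=I$ and $\tilde f(0,0)=1$. For large $s$ we define the \emph{rescaled solution} at $z$ by
\[
U(y,s)=\zeta(e^{-s/8}y)\,e^s\,\tilde u(e^{-s/2}y,-e^{-s}) .
\]
By \eqref{eq:reg} we have $0\le U\le C(1+|y|^2)$, $|D^2U|\le C$ and
\begin{equation}\label{eq:U}
\partial_sU+\cL U=-\Chi_{\{U>0\}}+E,\qquad \|E\|\le Ce^{-s/2},\qquad \sup_{B_R}|E|\le C_Re^{-s/2}.
\end{equation}
Indeed, $|E|\le Ce^{-s/2}(1+|y|)$ for $|y|\le e^{s/8}$, and elsewhere $E$ is polynomially bounded.

We introduce the energy $\cW(U)=\frac12\cB(U,U)+\la U,1\ra$ and the compact sets
\begin{align*}
\cP&=\big\{m_0+\tfrac12y\cdot My:\ m_0\ge0,\ M\ge0,\ m_0+\operatorname{tr}M=1\big\},\\
\cT&=\big\{\tfrac12(e\cdot y)^2:\ |e|=1\big\}\subset\cP .
\end{align*}
Every $p\in\cP$ satisfies $\cL p=-1$. Hence $1-p\in\ker\cL$, $Pp=1$ and
\begin{equation}\label{eq:WB}
\cW(U)-\tfrac12=\tfrac12\cB(U-p,U-p).
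\end{equation}
We use the classification \cite[Lemmas 6.2 and 6.3]{CPS04}: a nonnegative solution of $\cL U=-\Chi_{\{U>0\}}$ with quadratic growth is zero, or equals $\frac12(e\cdot y)_+^2$ with $|e|=1$, or belongs to $\cP$. The corresponding energies are $0$, $\frac14$ and $\frac12$.

\begin{lemma}\label{L.mono}
For a suitable constant $C$ let $W(s)=\cW(U(s))-\frac12+Ce^{-s}$. Then the following hold.
\begin{enumerate}
\item We have $W'\le-\frac12\|\partial_sU\|^2$. If $z\in\partial\{u>0\}$, then $W(\infty)=-\frac14$ or $W(\infty)=0$. We call $z$ \emph{regular} in the first case and \emph{singular} in the second.
\item If $z$ is singular, then $W\ge0$, and for all $p\in\cP$
\begin{equation}\label{eq:monneau}
\frac{d}{ds}\|U-p\|^2\le-4W+Ce^{-s/2}.
\end{equation}
Moreover $U(s)$ converges to an element of $\cP$, in $L^2(\gamma)$ and locally uniformly.
\item The set of pairs $(z,c)$ such that $z$ is singular for $c$ is relatively closed in $\{(z,c):f(z)>0\}$.
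\end{enumerate}
\end{lemma}

\begin{proof}
Since $\partial_sU=0$ almost everywhere in $\{U=0\}$, we have $\frac d{ds}\cW(U)=-\|\partial_sU\|^2+\la\partial_sU,E\ra$. This gives the inequality for $W'$. It follows that every limit of $U(s_k+\cdot)$, $s_k\to\infty$, is stationary and is covered by the classification. Near $z$ we have $\Delta u-\partial_tu\ge f(z)/2$ in $\{u>0\}$. The usual comparison with a multiple of $|x|^2-t$ therefore gives
\begin{equation}\label{eq:nondeg}
\sup_{Q_r^-(z')}u\ge C^{-1}r^2\qquad\text{for }z'\in\overline{\{u>0\}}\text{ near }z .
\end{equation}
So the limit is not zero if $z\in\partial\{u>0\}$.

The function $V=U-p$ solves $\partial_sV+\cL V=\Chi_{\{U=0\}}+E$, and $V\le0$ on $\{U=0\}$. Testing with $V$ and using \eqref{eq:WB} yields \eqref{eq:monneau}. Choosing for $p$ a subsequential limit of $U(s)$ we obtain the convergence.

Finally, for fixed $s$ the value $W(s)$ is continuous in $(z,c)$ by Theorem \ref{T.limit}. Hence $W\ge0$ is a closed condition, and it characterizes the singular points among the zeros of $u$.
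\end{proof}

The next lemma is known in the Euclidean case, see \cite{CPS04,LM15}. We include the short proof.

\begin{lemma}\label{L.regular}
Near a regular point we have $\{u>0\}=\{x_n>\varphi(x',t)\}$ in suitable coordinates, where $\varphi$ is continuous and $\varphi(\cdot,t)\in C^1$.
\end{lemma}

\begin{proof}
After a rotation and along a sequence $r\to0$, the functions $u_r(x,t)=r^{-2}\tilde u(rx,r^2t)$ and their gradients converge locally uniformly to $\frac12(x_n)_+^2$ and its gradient. For $t>0$ this follows from uniqueness for the Cauchy problem. Fix $K>1$ and a unit vector $e$ with $e_n\ge1/K$. Then $\psi=K\partial_eu_r-u_r\ge-o(1)$ in $Q_1$. In $\{u_r>0\}$ the rescaled heat operator applied to $\psi$ gives $1+o(1)$, and $\psi=0$ on $\{u_r=0\}$. If $\psi(\bar x,\bar t)<0$ at a point of $Q_{1/2}$, the minimum principle for $\psi+\frac1{4n+4}(|x-\bar x|^2+\bar t-t)$ in $\{u_r>0\}\cap Q_{1/2}^-(\bar x,\bar t)$ gives a contradiction.

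Thus $u_r$ is nondecreasing in all these directions. With \eqref{eq:nondeg} it follows that each time slice of $\{u_r>0\}$ is locally a Lipschitz epigraph. By Lemma \ref{L.mono} all nearby free boundary points are regular, so the same argument applies at each of them. Hence the free boundary coincides with the graph of $\varphi$, which is therefore closed, and $\varphi$ is continuous. Since $K$ is arbitrary, $\varphi(\cdot,t)$ is strictly differentiable at every point and thus of class $C^1$.
\end{proof}

\subsection{The zero set near a singular point}

In this subsection $U$ is the rescaled solution at a singular point. If $U$ is close to $\cT$, then by \eqref{eq:monneau} it approaches $\cT$ exponentially unless $W$ is comparatively small. We first describe the latter situation.

\begin{lemma}\label{L.flat}
For every $\lambda>0$ there is $\lambda_1\in(0,\lambda)$ such that
\[
\dist(U(s),\cT)\le d\le\lambda_1,\quad W(s)+e^{-s/4}\le\lambda_1d^2\quad\Longrightarrow\quad\dist(U(s),\cP)\le\lambda d .
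\]
\end{lemma}

\begin{proof}
Consider a sequence $U_k,s_k,d_k$ that satisfies the assumptions with $\lambda_1\to0$. After rotations we may assume that $\|U_k(s_k)-p_0\|\le d_k$ with $p_0=\frac12y_n^2$. Let $V_k(s)=(U_k(s_k+s)-p_0)/d_k$ for $0\le s\le1$. By Lemma \ref{L.mono} and \eqref{eq:WB} we have $\int_0^1\|\partial_sV_k\|^2\to0$ and $\cB(V_k,V_k)\le o(1)$. Hence a subsequence converges in $L^2(\gamma)$, uniformly in $s$, and weakly in $H^1(\gamma)$ to a function $q$ that is independent of $s$. Moreover
\[
\partial_sV_k+\cL V_k=\mu_k+o(1),\qquad \mu_k=d_k^{-1}\Chi_{\{U_k=0\}},
\]
with an error that tends to zero in $L^2(\gamma)$. On $\{U_k=0\}$ we have $V_k=-p_0/d_k$, so testing with $V_k$ gives $\int_0^1\la\mu_k,p_0\ra\le Cd_k$. Testing with $1-p_0\in\ker\cL$ gives $\int_0^1\la\mu_k,1-p_0\ra\to0$. Thus $\mu_k\to0$ in $L^1$ and $q\in\ker\cL$.

Since $V_k\ge0$ on $\{y_n=0\}$, the same holds for the polynomial $q$. Therefore $p_0+d_kq\ge-Cd_k^2|y|^2$. Adding $Cd_k^2|y|^2$ and normalizing we obtain an element of $\cP$. It follows that $\dist(U_k(s_k),\cP)=o(d_k)$.
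\end{proof}

We next construct test functions that vanish on $\{U=0\}$. Let
\begin{equation}\label{eq:h}
h_0=\sqrt\pi\,|y_n|-\tfrac12y_n^2,\qquad h_j=\tfrac12y_j|y_n|\quad(1\le j\le n-1),\qquad h_n=\tfrac1{\sqrt2}y_n ,
\end{equation}
and let $\ell_0,\dots,\ell_n$ be an orthonormal basis of the affine functions.

\begin{lemma}\label{L.test}
\begin{enumerate}
\item There are $\kappa=\kappa(n)\in(0,1)$ and, for small $\delta>0$, functions $h_j^\delta$ with
\[
\|h_j^\delta-h_j\|_1+\|\delta\partial_\delta h_j^\delta\|\le C\delta^\kappa
\]
and the following property. Given $C_1$, if $\delta$ is sufficiently small and $\|U(s)-\frac12y_n^2\|\le C_1\delta$, then $h^\delta_j=0$ on $\{U(s)=0\}$.
\item For every $\rho>0$ there is $\lambda>0$ with the following property. If $p\in\cP\setminus\cT$, then there are functions $\tilde\ell_j$, depending only on $p$ and $\rho$, such that $\|\tilde\ell_j-\ell_j\|_1\le\rho$ and such that $\tilde\ell_j=0$ on $\{U(s)=0\}$ whenever
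\[
\sup_{[s-1,s]}\|U-p\|+e^{-s/2}\le\lambda\dist(p,\cT).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For the first claim let $\rho=\delta^{1/(n+5)}$, $R^2=\log(1/\rho)$ and
\[
h_j^\delta=h_j\,\big(1-\zeta(y_ne_n/\rho)\big)\,\zeta(2y/R).
\]
We have $|h_j|\le C|y_n|(1+|y|)$ and $|\nabla h_j|\le C(1+|y|)$. Hence the norms in question are at most $C(\rho^{1/2}+e^{-R^2/64})$. Suppose that $U(\bar y,s)=0$ with $|\bar y|\le R$ and $|\bar y_n|\ge\rho$. Then $U\le C|y-\bar y|^2$, so $\frac12y_n^2-U\ge\rho^2/16$ on $B_{\rho/C}(\bar y)$. This gives $\|U-\frac12y_n^2\|^2\ge C^{-1}\rho^{n+4}e^{-R^2/2}\ge C^{-1}\delta$, which contradicts the assumption for small $\delta$.

For the second claim we rotate so that $p=m_0+\frac12\sum m_jy_j^2$ with $m_1\le\dots\le m_n$. Then $d:=\dist(p,\cT)\le C(m_0+m_{n-1})$. By \eqref{eq:U} we have $(\partial_s+\cL)(p-U)\le|E|$. The local maximum principle therefore gives $p\le C_R\lambda d$ on $\{U(s)=0\}\cap B_R$. If $m_0\ge d/2C$, this set is empty for small $\lambda$. Otherwise $n\ge2$ and the set is contained in $\{y_{n-1}^2+y_n^2\le C_R\lambda\}$. A subspace of codimension two has zero capacity. Hence we can first choose $\tilde\ell_j\in C_c^\infty$ vanishing near $\{y_{n-1}=y_n=0\}$, then $R$, and then $\lambda$.
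\end{proof}

\section{The difference of two singular solutions}\label{S4}

\subsection{An indefinite quadratic form}

With the functions \eqref{eq:h} we define
\[
\cQ(Z)=\|Z\|^2-2\sum_{j=0}^n\la Z,h_j\ra^2,\qquad
\cD(Z)=\cB(Z,Z)-2\sum_{j=0}^n\la Z,h_j\ra\,\cB(Z,h_j).
\]
Suppose that $\partial_sZ+\cL Z=-\mu$, where $\mu Z\ge0$ and $\mu$ is concentrated on $\{y_n=0\}$. Since all $h_j$ vanish on this hyperplane, we formally have $\frac d{ds}\cQ(Z)\le-2\cD(Z)$, whatever $\mu$ is. The $h_j$ are chosen so that $\cD$ is nonnegative.

\begin{lemma}\label{L.form}
There are constants $C,\kappa_0>0$, depending only on $n$, such that for all $Z\in H^1(\gamma)$ the following hold.
\begin{enumerate}
\item $\cD(Z)\ge0$.
\item $\|Z\|_1^2\le C(\cD(Z)+\|Z\|^2)$ and $|\cB(Z,Z)|\le C\cD(Z)^{1/2}\|Z\|_1$.
\item $\cQ(\sum_j\beta_jh_j)\le-|\beta|^2$ for $\beta\in\R^{n+1}$, and $\cQ(Z)\ge-\frac85\|Z\|^2$.
\item If $\cQ(Z)\le\frac18\|Z\|^2$, then $\|PZ\|\ge\kappa_0\|Z\|$.
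\end{enumerate}
\end{lemma}

\begin{proof}
We expand $Z$ in orthonormal Hermite polynomials in $y'=(y_1,\dots,y_{n-1})$. We split each coefficient, which is a function of $y_n$, into its even and its odd part. Both forms decouple. On a component $\varphi(y_n)$ of tangential degree $l$, the form $\cB$ becomes
\[
\cB_l(\varphi,\varphi)=\|\varphi'\|^2+\big(\tfrac l2-1\big)\|\varphi\|^2 .
\]
The moments of $|y_n|$ of order $1,2,3,4$ are $2/\sqrt\pi$, $2$, $8/\sqrt\pi$ and $12$.

If $l\ge2$, or if $l=1$ and $\varphi$ is odd, then $\cD=\cB_l\ge0$, with equality exactly on $\ker\cL$. If $l=0$ and $\varphi$ is odd, then $h_n$ is the only eigenfunction with a negative eigenvalue. Passing from $\cB$ to $\cD$ reverses the sign of this eigenvalue, so $\cD$ is positive definite.

Let $l=1$ and let $\varphi$ be even. Write $\varphi=th+\psi$ with $h=|y_n|/\sqrt2$ and $\psi\perp h$. Since $\|h\|=1$ and $\cB_1(h,h)=0$, we get
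\[
\cD=\cB_1(\psi+th,\psi-th)=\cB_1(\psi,\psi).
\]
Let $\psi_0$ be the mean of $\psi$ and $\psi_1=\psi-\psi_0$. From $\psi\perp h$ and $\la h,1\ra^2=2/\pi$ we obtain $\psi_0^2\le(\frac\pi2-1)\|\psi_1\|^2$. As $\psi_1$ is even, $\|\psi'\|^2\ge\|\psi_1\|^2$. Therefore $\cD\ge(1-\frac\pi4)\|\psi_1\|^2$, and $\cD$ vanishes only for $\psi=0$.

Let finally $l=0$ and let $\varphi$ be even. Denote by $H$ the closed span in $H^1$ of the even Hermite polynomials of degree at least four. On $H$ we have $\cB_0(\psi,\psi)\ge\|\psi\|^2$. The moments give $h_0=1+h^\sharp$ with $h^\sharp\in H$ and
\[
\|h^\sharp\|^2=2\pi-6,\qquad \cB_0(h^\sharp,h^\sharp)=4-\pi .
\]
Write $\varphi=\varphi_0+\varphi_1(y_n^2-2)+\psi$ with $\psi\in H$. Put $X=\la\psi,h^\sharp\ra$ and $Y=\cB_0(\psi,h^\sharp)$. Then
\begin{align*}
\cD&=-\varphi_0^2+\cB_0(\psi,\psi)-2(\varphi_0+X)(Y-\varphi_0)\\
&=(\varphi_0+X-Y)^2+\cB_0(\psi,\psi)-X^2-Y^2 .
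\end{align*}
The Gram matrix $G$ of the functionals $X,Y$ on the Hilbert space $(H,\cB_0)$ has the entries
\[
G_{11}=\la h^\sharp,\cL^{-1}h^\sharp\ra\le2\pi-6,\qquad G_{12}=2\pi-6,\qquad G_{22}=4-\pi .
\]
The matrix $I-G$ has a positive diagonal and
\[
\det(I-G)\ge(7-2\pi)(\pi-3)-4(\pi-3)^2=(\pi-3)(19-6\pi)>0 .
\]
Hence $X^2+Y^2<\cB_0(\psi,\psi)$ for $\psi\ne0$. Thus $\cD\ge0$, with equality only if $\varphi_0=0$ and $\psi=0$.

This proves the first claim. It also shows that the null space of $\cD$ is
\[
N=\ker\cL\oplus\operatorname{span}\{h_1,\dots,h_{n-1}\},
\]
and $\cB$ vanishes on $N\times N$. The first inequality of the second claim follows from $\cD(Z)\ge\|Z\|_1^2-C\|Z\|\|Z\|_1$. By compactness of $H^1(\gamma)\subset L^2(\gamma)$ it implies that the $H^1$-distance of $Z$ from $N$ is at most $C\cD(Z)^{1/2}$. This gives the bound for $\cB(Z,Z)$.

The $h_j$ are mutually orthogonal, with $\|h_0\|^2=2\pi-5$ and $\|h_j\|=1$ for $j\ge1$. This gives the third claim. The functions $h_j-Ph_j$ are mutually orthogonal as well, with squared norms $2\pi-6$, $1-\frac2\pi$ and $0$. All of these are less than $\frac38$. Hence $\cQ(Z)\ge\frac14\|Z\|^2$ if $PZ=0$, and the last claim follows by continuity.
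\end{proof}

\subsection{Invariant cones}

We now assume that $z_*$ is singular for $c_*$, with blow-up $p_*\in\cP$. If $p_*\in\cT$ we choose the frame such that $p_*=\frac12y_n^2$. The next proposition says that the difference of two singular solutions cannot point in a direction in which $\cQ$ is negative.

\begin{proposition}\label{P.cone}
For every $C_0$ there is $\delta_0>0$ such that the following is impossible. The functions $U_1,U_2$ are rescaled solutions at singular points, $Z=U_1-U_2$, and for some $s_0\ge1/\delta_0$ and $\beta\in\R^{n+1}\setminus\{0\}$ we have
\begin{gather}
\|U_i(s_0-1)-p_*\|\le\delta_0,\qquad \Big\|Z(s_0)-\sum_j\beta_jh_j\Big\|\le\delta_0|\beta|,\label{eq:init}\\
\partial_sZ+\cL Z=-\mu+F,\qquad \|F\|_{-1}\le C_0e^{-s/4}(\|Z\|_1+|\beta|)\qquad\text{for }s\ge s_0,\label{eq:Z}
\end{gather}
where $\mu Z\ge0$ and $\mu=0$ in $\{U_1>0\}\cap\{U_2>0\}$.
\end{proposition}

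\begin{proof}
\emph{Step 1: Away from $\cT$.} We claim that there is $\lambda>0$ such that, for large $s_0$, there are no $s_2\ge s_0$ and $p\in\cP\setminus\cT$ with
\begin{gather}
\|U_i(s)-p\|+e^{-s/2}\le\lambda\dist(p,\cT)\qquad\text{for }s\ge s_2-1,\ i=1,2,\label{eq:away}\\
\|PZ(s_2)\|\ge\kappa_0\|Z(s_2)\|,\qquad \|Z(s_2)\|\ge|\beta|/2 .\label{eq:cone}
\end{gather}
Let $\Lambda=8/\kappa_0^2$, let $\rho$ be small, and take $\lambda$ and $\tilde\ell_j$ from Lemma \ref{L.test}. Assuming \eqref{eq:away} and \eqref{eq:cone} we set
\[
\Psi_2=\|Z\|^2-\Lambda\sum_j\la Z,\tilde\ell_j\ra^2 .
\]
Then $\Psi_2(s_2)\le-|\beta|^2/4$. For $s\ge s_2$ we have $\la\mu,\tilde\ell_j\ra=0$ and $\la\mu,Z\ra\ge0$. With $Z^\perp=Z-PZ$ we obtain from \eqref{eq:Z}
\[
\tfrac12\Psi_2'\le-\cB(Z^\perp,Z^\perp)+(\Lambda-1)\cB(PZ,PZ)+C(\rho+e^{-s/4})\|Z\|_1^2+Ce^{-s/4}|\beta|^2 .
\]
Here $\cB(Z^\perp,Z^\perp)\ge0$, $\cB(PZ,PZ)\le-\frac12\|PZ\|^2$ and $\|Z\|_1^2\le\cB(Z^\perp,Z^\perp)+2\|Z\|^2$. As long as $\Psi_2\le0$ we also have $\|Z\|^2\le4\Lambda\|PZ\|^2$. For small $\rho$ and large $s_0$ it follows that
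\[
\Psi_2'\le C^{-1}\Psi_2+Ce^{-s/4}|\beta|^2,
\]
and thus $\Psi_2\to-\infty$. This is impossible, since $\|Z\|$ is bounded.

If $p_*\notin\cT$, then for small $\delta_0$ the conditions \eqref{eq:away} and \eqref{eq:cone} hold with $s_2=s_0$ and $p=p_*$. This follows from \eqref{eq:init}, \eqref{eq:monneau} and Lemma \ref{L.form}. We may therefore assume that $p_*=\frac12y_n^2$.

\medskip
\emph{Step 2: Approach to $\cT$.} Let $\lambda'$ be a small multiple of $\lambda$, to be fixed in Step 4. Let $\lambda_1<1$ be given by Lemma \ref{L.flat} for $\lambda'$. We define
\[
d(s)^2=\dist(U_1(s),\cT)^2+\dist(U_2(s),\cT)^2+e^{-s/4}.
\]
By \eqref{eq:monneau} and \eqref{eq:init}, the value $d(s_0)$ tends to zero with $\delta_0$, and
\[
(d^2)'\le-\tfrac18\big(W_1+W_2+e^{-s/4}\big).
\]
Let $s_1\in[s_0,\infty]$ be the first time at which $W_1+W_2+e^{-s/4}\le\lambda_1d^2$. With $\alpha=\lambda_1/16$ we obtain
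\[
d(s)\le\delta(s):=2d(s_0)e^{-\alpha(s-s_0)}\qquad\text{for }s\in J:=[s_0,s_1+1].
\]

Let $p_1$ be the limit of $U_1$ and let $\bar p\in\cT$ be closest to $p_1$. If $p'\in\cT$ is closest to $U_1(s)$, then $\|p_1-p'\|\le Cd(s)$ by \eqref{eq:monneau}. Hence
\begin{equation}\label{eq:U1}
\|U_1(s)-\bar p\|\le Cd(s)\qquad\text{for all }s\ge s_0 .
\end{equation}
In particular $\bar p$ is close to $p_*$. After a small rotation we may assume that $\bar p=\frac12y_n^2$. Then the second inequality in \eqref{eq:init} holds with a constant that still tends to zero with $\delta_0$.

Since $Pp=1$ for all $p\in\cP$, we have the implication
\begin{equation}\label{eq:Zsmall}
\|PZ\|\ge\kappa_0\|Z\|\quad\Longrightarrow\quad\|Z\|\le\kappa_0^{-1}\big(\dist(U_1,\cP)+\dist(U_2,\cP)\big)\le Cd .
\end{equation}

\medskip
\emph{Step 3: The cone is invariant on $J$.} Let $\theta(s)=\delta(s)^{\kappa/2}$ and
\[
\Psi(s)=(1+\theta)\|Z\|^2-2\sum_j\la Z,h_j^{\delta(s)}\ra^2 .
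\]
Then $|\Psi-\cQ(Z)|\le C\theta\|Z\|^2$, and $\Psi(s_0)\le-\frac34|\beta|^2$ for small $\delta_0$. Consider the maximal subinterval of $J$ that contains $s_0$ and on which $\Psi<0$. There $\|PZ\|\ge\kappa_0\|Z\|$ by Lemma \ref{L.form}. By \eqref{eq:U1} and \eqref{eq:Zsmall} both $U_1$ and $U_2$ are within $C\delta(s)$ of $\frac12y_n^2$. Thus $\la\mu,h_j^{\delta}\ra=0$ by Lemma \ref{L.test}. We use \eqref{eq:Z}, the sign of $\mu Z$, and $e^{-s/4}\le\delta^2\le\delta^\kappa=\theta^2$ to find
\[
\tfrac12\Psi'\le-\cD(Z)-\theta\,\cB(Z,Z)+\tfrac12\theta'\|Z\|^2+C\theta^2\|Z\|_1^2+Ce^{-s/4}|\beta|^2 .
\]
By Lemma \ref{L.form} and Young's inequality, the second and the fourth term together are at most $\cD(Z)+C\theta^2\|Z\|^2$. Since $\theta'=-\frac12\alpha\kappa\theta$, we conclude for small $\delta_0$ that
\[
\Psi'\le Ce^{-s/4}|\beta|^2,\qquad\text{hence}\qquad\Psi\le-\tfrac12|\beta|^2 .
\]
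The subinterval is therefore all of $J$. As $\Psi\ge-2\|Z\|^2$, both inequalities in \eqref{eq:cone} hold at every time in $J$.

\medskip
\emph{Step 4: Conclusion.} If $s_1=\infty$, then $|\beta|/2\le\|Z\|\le Cd\to0$, a contradiction.

If $s_1<\infty$, let $d_1=d(s_1)$. Lemma \ref{L.flat} gives $\dist(U_i(s_1),\cP)\le\lambda'd_1$ for $i=1,2$, and \eqref{eq:Zsmall} gives $\|Z(s_1)\|\le C\lambda'd_1$. Hence there is a single $p\in\cP$ with $\|U_i(s_1)-p\|\le C\lambda'd_1$ for $i=1,2$. Since $e^{-s_1/4}\le\lambda_1d_1^2$, the definition of $d$ shows that $\dist(p,\cT)\ge d_1/2$ if $\lambda'$ is small. By \eqref{eq:monneau},
\[
\|U_i(s)-p\|+e^{-s/2}\le C\lambda'd_1\qquad\text{for all }s\ge s_1 .
\]
The constant here does not depend on $\lambda'$, so we can fix $\lambda'$ with $2C\lambda'\le\lambda$. Then \eqref{eq:away} and \eqref{eq:cone} hold with $s_2=s_1+1$, which contradicts Step 1.
\end{proof}

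\section{Generic signals}\label{S5}

\subsection{A Lipschitz estimate}

Let $\Sigma_{\rm sing}$ and $\Sigma_{\rm deg}$ be the sets of pairs $(z,c)$ such that $z\in\Gamma_T$ is singular, respectively degenerate, for the signal $c$.

\begin{proposition}\label{P.lip}
Let $\Sigma$ be one of these two sets and let $(z_*,c_*)\in\Sigma$. Then there are an injective linear map $\R^{n+1}\ni\beta\mapsto\phi_\beta\in C^\infty(\Gamma\times[0,T])$, a neighborhood $\mathcal O$ of $(z_*,c_*)$ and a constant $K$ such that
\begin{equation}\label{eq:lip}
|\beta|\le K\big(\dist(z_1,z_2)+\|c_1-c_2-\phi_\beta\|_{C^2}\big)
\end{equation}
for all $(z_1,c_1),(z_2,c_2)\in\Sigma\cap\mathcal O$ and all $\beta\in\R^{n+1}$.
\end{proposition}

\begin{proof}
We write $\psi=c_1-c_2-\phi_\beta$ and note that
\begin{equation}\label{eq:df}
f_1-f_2=-(\phi_\beta+\psi)\sigma_1-(a_1+c_2)(\sigma_1-\sigma_2).
\end{equation}

\emph{Step 1: Degenerate points.} In coordinates centered at $x_*$ let $\phi_\beta$ be the product of $\beta_0+\sum_{j\ge1}\beta_jx_j$, a fixed spatial cut-off function, and $\zeta((t-t_*)e_1/\tau)$. Since $\sigma_1\ge v_1\ge C^{-1}$ near $z_*$, we deduce from \eqref{eq:df} and \eqref{eq:stab} that
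\[
|(f_1-f_2)(z_1)|+|\nabla(f_1-f_2)(z_1)|\ge C^{-1}|\beta|-C\tau|\beta|-C\|\psi\|_{C^2}.
\]
The left-hand side equals $|f_2(z_1)|+|\nabla f_2(z_1)|$. By \eqref{eq:reg} this is at most $C\dist(z_1,z_2)$. For small $\tau$ we obtain \eqref{eq:lip}.

\medskip
\emph{Step 2: The pulses.} Now let $z_*$ be singular, with blow-up $p_*$. Let $C_0$ be the constant found in Step 4 below, which depends only on the bounds in Theorem \ref{T.limit} and on $(z_*,c_*)$. Let $\delta_0$ be given by Proposition \ref{P.cone}. Since $\{p_*=0\}$ is a null set, there are $\tilde h_j\in C_c^\infty(\{p_*>0\})$ with $\sum_j\|\tilde h_j-h_j\|\le\delta_0/2$. We then choose, in this order, a small $r=e^{-s_0/2}$, a small $\tau$, and finally $\mathcal O$ and $K$. Put
\[
H_\beta(\exp_{x_*}x)=f_*(z_*)\,r^2\sum_j\beta_j\tilde h_j(x/r),\qquad
\phi_\beta(x,t)=\frac{\vartheta'(t)H_\beta(x)}{v_*(z_*)} .
\]
Here $\vartheta$ is smooth and increases from $0$ to $1$ on $[t_*-r^2-2\tau,t_*-r^2-\tau]$. Let $I=[t_*-r^2-2\tau,t_*-r^2+\tau]$.

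By Lemma \ref{L.mono} and continuity we can arrange the following for $(z_i,c_i)\in\mathcal O\cap\Sigma$. The first condition in \eqref{eq:init} holds, $|t_i-t_*|<\tau$, and $u_i$ is bounded below by a positive constant on the support of $H_\beta$ for $t\in I$.

Suppose that \eqref{eq:lip} fails. For large $K$ we then have $\|\phi_\beta\|_{C^2}\le2\|c_1-c_2\|_{C^2}$, so $|\beta|$ is as small as we wish if $\mathcal O$ is small. Moreover
\[
\eta:=\int_0^T\|\phi_\beta\|_{L^\infty(\Gamma)}\,dt+\|\psi\|_{C^2}+\dist(z_1,z_2)\le C_1r^2|\beta|\le|\beta| ,
\]
where $C_1$ depends on the $\tilde h_j$ but not on $r$ or $\tau$. We verify the remaining assumptions of Proposition \ref{P.cone}, which gives a contradiction.

\medskip
\emph{Step 3: The initial condition.} On $I$ the function $\hat u=u_2+\vartheta H_\beta$ is nonnegative and has the same zero set as $u_2$. Hence it solves the obstacle problem with forcing term $\hat\Phi=\Phi_2-\vartheta'H_\beta+\vartheta\Delta H_\beta$. By \eqref{eq:fb} and \eqref{eq:stab} we have $\Phi_1-\Phi_2=-v_1\phi_\beta+O(\eta)$, so that
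\[
\Phi_1-\hat\Phi=\Big(1-\frac{v_1}{v_*(z_*)}\Big)\vartheta'H_\beta-\vartheta\Delta H_\beta+O(\eta).
\]
The bracket is $O(r)$ on the support of $\phi_\beta$. Before the pulse we have $|u_1-u_2|\le C|\beta|/K$ by \eqref{eq:stab}. Now \eqref{eq:comp} gives
\[
\|u_1-u_2-H_\beta\|_{L^\infty(\Gamma)}\le C(r^3+\tau+K^{-1})|\beta|\qquad\text{at time }t_1-r^2,
\]
with $C$ depending on the $\tilde h_j$. The function $u_2$ is Lipschitz, and $|f_1(z_1)-f_2(z_2)|\le C\eta$. For the difference $Z$ of the rescaled solutions at $z_1$ and $z_2$ we therefore obtain
\[
\Big\|Z(s_0)-\sum_j\beta_j\tilde h_j\Big\|\le C\Big(r+\frac{\tau+K^{-1}}{r^2}\Big)|\beta|+o(1)|\beta| ,
\]
where $o(1)\to0$ as $\mathcal O$ shrinks. This proves \eqref{eq:init}.

\medskip
\emph{Step 4: The equation.} Consider \eqref{eq:chart} for $\tilde u_1$ and $\tilde u_2$, for $-r^2\le t<0$ and $x$ in a fixed small ball. At these times $\phi_\beta=0$. From \eqref{eq:reg}, \eqref{eq:stab} and \eqref{eq:df} we deduce
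\begin{gather*}
|\tilde u_1-\tilde u_2|+|\tilde b_1-\tilde b_2|+|\mathbf g_1-\mathbf g_2|+|\nabla(A_1-A_2)|\le C\eta,\\
|A_1-A_2|+|\tilde f_1-\tilde f_2|\le C\eta\,(|x|+|t|^{1/2}).
\end{gather*}
For the second line we use that both differences vanish at the origin, and that $\nabla f_2$ and $\partial_tf_2$ are Lipschitz in $x$ and $\frac12$-H\"older in $t$. We also have $|D^2\tilde u_2|\le C$ and $\tilde u_2+|\nabla\tilde u_2|\le C(|x|+|t|^{1/2})$. Hence $\tilde Z=\tilde u_1-\tilde u_2$ solves
\[
\partial_t\tilde Z-\dv(A_1\nabla\tilde Z)-\mathbf g_1\cdot\nabla\tilde Z-\tilde b_1\tilde Z=-\tilde\mu+O\big(\eta(|x|+|t|^{1/2})\big),
\]
where $\tilde\mu=\tilde f_1(\Chi_{\{\tilde u_1>0\}}-\Chi_{\{\tilde u_2>0\}})$.

We pass to the variables $(y,s)$ and multiply by the cut-off function. The term $\tilde\mu$ becomes a function $\mu$ with the required sign and support. We estimate the remaining terms with $\|\dv G\|_{-1}\le C\|G\|$. On $\{|y|\le2e^{s/8}\}$ we have $|A_1-I|\le Ce^{-3s/8}$. So the terms with $A_1-I$, $\mathbf g_1$ and $\tilde b_1$ contribute at most $Ce^{-3s/8}\|Z\|_1$ to $\|F\|_{-1}$. The $O$-term contributes at most $C\eta e^{-s/2}$. The commutators with the cut-off function have the form $\dv G+G_0$, where $G$ and $G_0$ are bounded by $Ce^s|\tilde Z|\le Ce^s\eta$ and supported in $\{|y|\ge e^{s/8}\}$. They contribute at most $C\eta e^{-s}$. Since $\eta\le|\beta|$, this proves \eqref{eq:Z} with a constant $C_0$ that is independent of the choices in Step 2.
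\end{proof}

\subsection{The singular set}

\begin{theorem}\label{T.main}
For almost every signal the solution of \eqref{eq1}-\eqref{eq5} has the following properties.
\begin{enumerate}
\item Every compact subset of $\Gamma_T$ contains only finitely many degenerate points.
\item Every compact subset of $\Gamma_T$ without degenerate points contains only finitely many singular points.
\end{enumerate}
In particular, all free boundary points outside a countable relatively closed subset of $\Gamma_T$ are regular.
\end{theorem}

\begin{proof}
Let $c$ be as in \eqref{eq:random}. Let $\Sigma$, $(z_*,c_*)$, $\phi_\beta$, $\mathcal O$ and $K$ be as in Proposition \ref{P.lip}. We may assume that $\mathcal O$ is open and that its projection to $\Gamma_T$ lies in a bounded coordinate chart. For some $N$ there is a linear map $\beta\mapsto\phi'_\beta\in\operatorname{span}\{\varphi_1,\dots,\varphi_N\}$ with $\|\phi'_\beta-\phi_\beta\|_{C^2}\le|\beta|/2K$. If $\hat c$ is any smooth function and $(z_i,\hat c+\phi'_{\beta_i})\in\Sigma\cap\mathcal O$ for $i=1,2$, then \eqref{eq:lip} gives
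\[
|\beta_1-\beta_2|\le2K\dist(z_1,z_2).
\]
Thus $\{(z,\beta):(z,\hat c+\phi'_\beta)\in\Sigma\cap\mathcal O\}$ is the graph of a Lipschitz map from a bounded subset of $\R^{n+1}$ to $\R^{n+1}$. We extend this map to a Lipschitz map on a ball. By the area formula \cite[Section 3.3]{EG15} almost every $\beta$ has only finitely many preimages.

Let $\mathcal E$ be the set of signals $c$ for which $(z,c)\in\Sigma\cap\mathcal O$ for infinitely many $z$. It is a Borel set, because $\Sigma$ is locally closed by Lemma \ref{L.mono} and Theorem \ref{T.limit}. We have shown that $\{\beta:\hat c+\phi'_\beta\in\mathcal E\}$ is a null set for every $\hat c$. By Fubini's theorem, for any fixed $(\omega_k)_{k>N}$ the set of $(\omega_1,\dots,\omega_N)$ with $c\in\mathcal E$ is a Lebesgue null set. Hence $c\in\mathcal E$ has probability zero.

The space of pairs $(z,c)$ is separable and metrizable, so countably many sets $\mathcal O$ cover $\Sigma$. Almost surely, therefore, every degenerate point is isolated among the degenerate points, and every singular point is isolated among the singular points. The degenerate points form a closed set, which gives the first claim. By Lemmas \ref{L.deg} and \ref{L.mono}, a limit of singular points in $\Gamma_T$ is singular or degenerate. This gives the second claim.
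\end{proof}

\begin{corollary}\label{C.main}
For almost every signal the map $t\mapsto\Chi_{\{u(\cdot,t)>0\}}$ is continuous from $(0,T)$ to $L^1(\Gamma)$. For all $t$ outside a countable relatively closed subset of $(0,T)$, the boundary of $\{u(\cdot,t)>0\}$ is empty or a compact $C^1$ hypersurface of $\Gamma$.
\end{corollary}

\begin{proof}
The second claim follows from Theorem \ref{T.main} and Lemma \ref{L.regular}. The same results show that every time slice of the free boundary has measure zero. Away from the free boundary $\Chi_{\{u>0\}}$ is locally constant in space-time, so the first claim follows by dominated convergence.
\end{proof}

We finally turn to the classical parabolic obstacle problem. Here ``almost every'' is defined through \eqref{eq:random} without the positivity condition.

\begin{theorem}\label{T.classical}
Let $\Gamma$ be a closed Riemannian manifold or a smooth bounded domain in $\R^n$, of any dimension. Fix continuous nonnegative initial and boundary data. Then for almost every $f\in C^\infty(\overline\Gamma\times[0,T])$ the solution of
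\[
\min\{u,\ \partial_tu-\Delta u+f\}=0
\]
has the properties stated in Theorem \ref{T.main}. In particular, for almost every $f>0$ each compact subset of $\Gamma\times(0,T)$ contains only finitely many singular points.
\end{theorem}

\begin{proof}
Set $c=-f$, $b=0$, $a_1=a_4=0$ and $\sigma=v=1$ in the preceding proofs, so that $\Phi=f$. The estimate \eqref{eq:stab} is then \eqref{eq:comp}, and \eqref{eq:reg} holds locally by the last paragraph of the proof of Theorem \ref{T.limit}. All other arguments use only these two estimates, \eqref{eq:comp}, \eqref{eq:obs} and \eqref{eq:df}, in a neighborhood of an interior point.
\end{proof}

\begin{remark}\label{R.sharp}
In Theorem \ref{T.classical} ``finitely many'' cannot be replaced by ``no''. Let $\Gamma$ be closed, $u_0>0$ and $f>0$ with $\int_0^T\int_\Gamma f>\int_\Gamma u_0$. This is an open condition on $f$. It forces $u$ to have a first zero before time $T$. By Lemma \ref{L.regular} a regular point is preceded by other zeros, so this first zero is singular.
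\end{remark}

\begin{thebibliography}{99}
\small
\bibitem{Bla06} A.~Blanchet, On the singular set of the parabolic obstacle problem, J. Differential Equations 231 (2006).
\bibitem{Caf77} L.~Caffarelli, The regularity of free boundaries in higher dimensions, Acta Math. 139 (1977).
\bibitem{CPS04} L.~Caffarelli, A.~Petrosyan, H.~Shahgholian, Regularity of a free boundary in parabolic potential theory, J. Amer. Math. Soc. 17 (2004).
\bibitem{EG15} L.~C.~Evans, R.~F.~Gariepy, Measure theory and fine properties of functions, revised edition, CRC Press, 2015.
\bibitem{FRS20} A.~Figalli, X.~Ros-Oton, J.~Serra, Generic regularity of free boundaries for the obstacle problem, Publ. Math. IH\'ES 132 (2020).
\bibitem{FRS24} A.~Figalli, X.~Ros-Oton, J.~Serra, The singular set in the Stefan problem, J. Amer. Math. Soc. 37 (2024).
\bibitem{FS19} A.~Figalli, J.~Serra, On the fine structure of the free boundary for the classical obstacle problem, Invent. Math. 215 (2019).
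\bibitem{FNV26} S.~Flores Sep\'ulveda, B.~Niethammer, J.~J.~L.~Vel\'azquez, On the shape of the positivity region for a free boundary problem describing cell polarization, arXiv:2605.03553.
\bibitem{GK81} A.~Goldbeter, D.~E.~Koshland, An amplified sensitivity arising from covalent modification in biological systems, Proc. Natl. Acad. Sci. USA 78 (1981).
\bibitem{HSY92} B.~Hunt, T.~Sauer, J.~Yorke, Prevalence: a translation-invariant ``almost every'' on infinite-dimensional spaces, Bull. Amer. Math. Soc. 27 (1992).
\bibitem{Kim26} S.~Kim, Generic regularity for the classical obstacle problem in dimension five, arXiv:2611.39276.
\bibitem{Lie96} G.~M.~Lieberman, Second order parabolic differential equations, World Scientific, 1996.
\bibitem{LM15} E.~Lindgren, R.~Monneau, Pointwise regularity of the free boundary for the parabolic obstacle problem, Calc. Var. Partial Differential Equations 54 (2015).
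\bibitem{LNRV21} A.~Logioti, B.~Niethammer, M.~R\"oger, J.~J.~L.~Vel\'azquez, A parabolic free boundary problem arising in a model of cell polarization, SIAM J. Math. Anal. 53 (2021), arXiv:2006.16155.
\bibitem{LNRV23} A.~Logioti, B.~Niethammer, M.~R\"oger, J.~J.~L.~Vel\'azquez, Qualitative properties of solutions to a non-local free boundary problem modeling cell polarization, arXiv:2202.06289.
\bibitem{LNRV24} A.~Logioti, B.~Niethammer, M.~R\"oger, J.~J.~L.~Vel\'azquez, Interface behavior for the solutions of a mass conserving free boundary problem modeling cell polarization, arXiv:2402.03034.
\bibitem{MS88} J.~Mallet-Paret, G.~R.~Sell, Inertial manifolds for reaction diffusion equations in higher space dimensions, J. Amer. Math. Soc. 1 (1988).
\bibitem{MR26} A.~Mart\'inez, X.~Ros-Oton, Dimension of the singular set in the parabolic obstacle problem, arXiv:2603.06352.
\bibitem{MZ98} F.~Merle, H.~Zaag, Optimal estimates for blowup rate and behavior for nonlinear heat equations, Comm. Pure Appl. Math. 51 (1998).
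\bibitem{Mon03} R.~Monneau, On the number of singularities for the obstacle problem in two dimensions, J. Geom. Anal. 13 (2003).
\bibitem{NRV20} B.~Niethammer, M.~R\"oger, J.~J.~L.~Vel\'azquez, A bulk-surface reaction-diffusion system for cell polarization, Interfaces Free Bound. 22 (2020).
\bibitem{NRV26} B.~Niethammer, M.~R\"oger, J.~J.~L.~Vel\'azquez, Localization properties of a free boundary problem for cell polarization, arXiv:2609.20609.
\bibitem{RR14} A.~R\"atz, M.~R\"oger, Symmetry breaking in a bulk-surface reaction-diffusion model for signalling networks, Nonlinearity 27 (2014).
\bibitem{Sch74} D.~G.~Schaeffer, An example of generic regularity for a non-linear elliptic equation, Arch. Rational Mech. Anal. 57 (1974).
\bibitem{Wei99} G.~S.~Weiss, Self-similar blow-up and Hausdorff dimension estimates for a class of parabolic free boundary problems, SIAM J. Math. Anal. 30 (1999).
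\end{thebibliography}

\end{document}
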